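\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CB}{\mathcal B}
\newcommand{\CS}{\mathcal S}
\newcommand{\CO}{\mathcal O}
\newcommand{\bp}{\mathbf p}
\newcommand{\ii}{\mathbf i}
\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Total positivity and compactified symmetric spaces]{Total Positivity and Wonderful Compactifications of Symmetric Spaces}
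\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the totally nonnegative part of the wonderful compactification of an adjoint symmetric space is a regular CW complex homeomorphic to a closed ball. We parametrize its cells, determine their closure relations, and construct a positive Bruhat atlas. The results hold for every Satake diagram, including those excluded from Bao's theory of total positivity for symmetric spaces. For the excluded diagrams we show that no real involution gives a suitable base point, and we construct one by other means.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{} Lusztig \cite{Lu94} defined the totally nonnegative parts of a split reductive group and of its flag varieties. For flag varieties, the cells and their closure relations are described in \cite{MR,Ri}. They form a regular CW complex, by Galashin, Karp and Lam \cite{GKL} in finite type and by Bao and He \cite{BH24} for Kac--Moody groups. For the wonderful compactification $\overline G$ of an adjoint group, the cells were found by He \cite{He}. He and Xie \cite{HX} recently proved that they form a regular CW complex. That the whole space is a ball was also proved by Evens and Karp \cite{EK}.

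Bao \cite{Bao} introduced the totally nonnegative part of a symmetric space $\CS=G/K$ and decomposed it into cells. This space is not compact, and Bao's theorem assumes that the Satake diagram satisfies
\begin{equation}\label{eq:parity}
\langle 2\rho_\bullet^\vee,\alpha_i\rangle\in 2\mathbb Z\qquad\text{for all } i\in I.
\end{equation}
This excludes the diagrams of $\mathfrak{su}(p,q)$ with $q-p$ positive and even, of $\mathfrak{so}^*(2n)$ with $n$ odd, and of $\mathfrak e_{6(-14)}$.

\subsection{} In this paper we compactify Bao's space, determine the topology of the compactification, and remove the assumption \eqref{eq:parity}.

Let $G$ be of adjoint type. Under \eqref{eq:parity}, the involution of \cite{Bao} has the form $\Int(\dot w^\bullet)\circ\delta$, where $\delta$ is a pinned automorphism. If \eqref{eq:parity} fails, the first assertion of Bao's theorem is false for every real involution (Proposition~\ref{prop:nogo}). We therefore replace $\dot w^\bullet$ by a suitable element $g_0\in U^-\dot w^\bullet T_{>0}$. The automorphism $\Int(g_0)\circ\delta$ is no longer an involution, but its fixed-point group $K$ is still a symmetric subgroup with the given diagram. So $\CS=G/K$ is the same variety, and only the base point $o=eK$ has moved.

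\subsection{} Let $X$ be the wonderful compactification of $\CS$, and put
\[
X_{\ge0}=\overline{G_{>0}\cdot o}\subset X(\R).
\]
The map $gK\mapsto gg_0\delta(g)^{-1}$ extends to a morphism $X\to\overline G$. We stratify $X$ by the preimages $\mathring X_u$ of the $B^-\times B^+$-orbits and put $X_u^{>0}=X_{\ge0}\cap\mathring X_u$. Under \eqref{eq:parity}, the strata inside $\CS$ are Bao's double Bruhat cells.

The labels $u$ lie in the Weyl group $\hat W$ of a Kac--Moody group $\hat G$. Its Dynkin diagram is that of $G$, with one new node for each $\tau$-orbit of white nodes. Let $R$ be the set of new nodes, and for $J\subset R$ let $c_J$ be the product of the new simple reflections outside $J$. Each minimal coset representative $z\in W^\bullet$ of $W/W_{I_\bullet}$ gives an element $\hat z=z\,c_\emptyset\, w^\bullet\delta(z)^{-1}$. The cells are indexed by either of the sets
\[
\sQ=\{u\in\hat W\mid u\le\hat z\text{ for some }z\in W^\bullet\},\qquad
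\sP=\{(J,v,w)\mid v\in W^JW_{I_\bullet},\ w\in W^\bullet,\ v\le w\},
\]
which are related by $\phi(J,v,w)=v\,c_J\,w^\bullet\delta(w)^{-1}$.

\subsection{} Let $X^0\subset X$ be the standard affine chart, let $\bp:\C^R\to X^0$ be its toric slice, and let $G^{>0}_{\mathbf v_+,\mathbf w}$ be the Marsh--Rietsch set. Our main result holds for every Satake diagram.

\begin{thmintro}[Theorem~\ref{thm:main}]
\begin{enumerate}
\item We have $X_{\ge0}=\bigsqcup_{u\in\sQ}X_u^{>0}$. The map $\phi:\sP\to\sQ$ is a bijection, and $(g,a)\mapsto g\,\bp(a)$ is a semi-algebraic isomorphism $G^{>0}_{\mathbf v_+,\mathbf w}\times\R^J_{>0}\xrightarrow{\sim}X^{>0}_{\phi(J,v,w)}$.
\item The closure of $X_u^{>0}$ is the union of the $X_{u'}^{>0}$ with $u'\in\sQ$ and $u\le u'$.
\item Each $X_u^{>0}$ is a connected component of $\mathring X_u(\R)$.
\item Each chart $\dot zX^0$ is isomorphic to the Schubert cell of $\hat z$ in the flag variety of $\hat G$, compatibly with the strata and with their positive parts.
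\item The cells form a regular CW complex. In particular, $X_{\ge0}$ is homeomorphic to a closed ball of dimension $\dim G/K$.
\end{enumerate}
\end{thmintro}

On the open orbit this gives Parts (1)--(6) and (8) of the main theorem of \cite{Bao} for all adjoint symmetric spaces (Corollary~\ref{cor:open}). We do not extend Part (7) of that theorem, on subtraction-free transition maps. For $(G\times G)/G$ we recover the regularity theorem of \cite{HX}.

\subsection{} Bruhat atlases are due to He, Knutson and Lu \cite{HKL}, and Huang \cite{Hu} constructed one for the compactification of $PSO(2n)/SO(2n-1)$. The labelling of $B\times B$-orbits by a larger Coxeter group is due to Chen and Dyer \cite{CD}. The notion of a positive Bruhat atlas, and its use in proving regularity, are due to He and Xie. In the group case our $\hat G$ is their atlas group, and our chart maps are built from the same ingredients as theirs. Bao and Song \cite{BS} study the algebraic geometry of the closures of double Bruhat cells in $X$. Lusztig \cite{Lu22} has a different notion of total positivity for certain symmetric spaces.

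Three difficulties are absent in the group case. No cell decomposition of $X_{\ge0}$ was known beforehand. When there are black nodes, the embedding $gK\mapsto g\theta(g)^{-1}$ need not preserve positivity, so we cannot restrict the known results from $\overline G$. Finally, the charts need not cover $X$, and we must prove that they cover $X_{\ge0}$. Our proofs do not use the main theorem of \cite{Bao} or of \cite{HX}. They rely on the results of \cite{BH24} for flag varieties.

\subsection{} In \S2 we construct the base point and recall the facts we need on wonderful compactifications and flag varieties. In \S\S3.1--3.2 we define the posets and the strata and state the main theorem. We construct the charts in \S3.3, prove their positivity in \S3.4, and show that they cover $X_{\ge0}$ in \S3.5. The proof is completed in \S3.6.

\section{Preliminaries}

\subsection{Groups and Satake diagrams}
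Let $G$ be a semisimple complex group of adjoint type, split over $\R$, with pinning $(T,B^\pm,x_i,y_i;\,i\in I)$, root system $\Phi$ and Weyl group $W$. The representatives $\dot w$ are built from $\dot s_i=x_i(-1)y_i(1)x_i(-1)$. For $b\ne0$ we have
\begin{equation}\label{eq:sl2}
x_i(b)\dot s_i=\dot s_iy_i(-b)=y_i(b^{-1})\alpha_i^\vee(b)x_i(-b^{-1}).
\end{equation}
We use the sets $U^\pm_{w,>0}$, $U^\pm_{>0}$, $U^\pm_{\ge0}$, $T_{>0}$, $G_{>0}=U^+_{>0}T_{>0}U^-_{>0}$ and $G_{\ge0}=\overline{G_{>0}}$ of \cite{Lu94}. Closures of sets of real points are taken in the Hausdorff topology. Unipotent elements, the $\dot w$ and the elements of $T_{>0}$ lift canonically to the simply connected cover $\tilde G$, and we keep the same notation for the lifts.

Fix a Satake diagram $(I=I_\bullet\sqcup I_\circ,\tau)$, and let $R$ be the set of $\tau$-orbits in $I_\circ$. For $J\subset R$, put $I_J=I_\bullet\cup\bigcup_{\kappa\in J}\kappa$. Attached to $I_J$ are the parabolic subgroups $P_J^\pm=L_JU_J^\pm$, the derived group $L_J'$ of the Levi subgroup $L_J$, its Weyl group $W_J$, and the set $W^J$ of minimal representatives of $W/W_J$. For $J=\emptyset$ we write $P^\pm$, $L$, $U_P^\pm$, $L'$, $W_\bullet$, $W^\bullet$, and we abbreviate $P=P^+$. Let $w_\bullet$ be the longest element of $W_\bullet$, let $2\rho_\bullet^\vee$ be the sum of the positive coroots of $L$, and put $w^\bullet=w_0w_\bullet=w_\bullet w_0$.

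An involution $\theta$ \emph{has the given diagram} if it preserves $T$, is trivial on $L'$, and satisfies $\theta\alpha_i=-w_\bullet\alpha_{\tau i}$. Every involution is conjugate to one of this form for some Satake diagram. For $i\in\kappa\in R$ put $\bar\alpha_\kappa=\alpha_i-\theta\alpha_i$. These characters form a basis of the character lattice of $T/T^\theta$.

Let $\delta$ be the pinned automorphism with $\alpha_{\delta i}=-w_0\alpha_{\tau i}$. Then $\Int(\dot w^\bullet)\circ\delta$ agrees with $\theta$ on $L$ and exchanges $U_P^+$ and $U_P^-$. For $z\in W^\bullet$ put
\[
z^*=w^\bullet\delta(z)^{-1}.
\]
Then $\ell(z)+\ell(z^*)=\ell(w^\bullet)$ and $\dot w^\bullet=\dot z^*\delta(\dot z)$. The map $z\mapsto z^*$ is a bijection onto the set of minimal representatives of $W_\bullet\backslash W$.

\subsection{The base point}
\begin{definition}
Let $g_0=n_0\dot w^\bullet t_0$ with $n_0\in U_P^-(\R)$ and $t_0\in T_{>0}\cap Z(L)$. Put $\Theta=\Int(g_0)\circ\delta$ and $K=G^\Theta$. We call $g_0$ \emph{admissible} if the following hold.
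\begin{enumerate}[label=(A\arabic*)]
\item We have $K=n_1G^\theta n_1^{-1}$, where $\theta$ is an involution with the given diagram and $n_1\in U_P^-$. Both $n_0$ and $n_1$ commute with $M=L'T^\theta$.
\item If $\theta\alpha_i=-\alpha_i$, then $\Theta(x_i(b))=y_i(-b)$ and $\Theta(y_i(b))=x_i(-b)$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:base}
Every Satake diagram has an admissible element. If \eqref{eq:parity} holds, then $g_0=\dot w^\bullet$ is admissible and $\Theta$ is the involution of \cite{Bao}.
\end{proposition}

\begin{proof}
Since $\dot w_0=\dot w_\bullet\dot w^\bullet=\dot w^\bullet\dot w_\bullet$, we have $(\dot w^\bullet)^2=(2\rho_\bullet^\vee)(-1)$ in $G$. So under \eqref{eq:parity} the automorphism $\Theta=\Int(\dot w^\bullet)\circ\delta$ is an involution. It sends $x_i(b)$ to $\dot w_\bullet^{-1}y_{\tau i}(-b)\dot w_\bullet$ and $y_i(b)$ to $\dot w_\bullet^{-1}x_{\tau i}(-b)\dot w_\bullet$. This gives the second assertion.

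We may treat the irreducible factors of the diagram separately, so it remains to consider the three families in \S1.1. For these, $G$ is simple, $\delta=1$, (A2) is vacuous, and the pair is Hermitian of non-tube type. Condition \eqref{eq:parity} fails exactly at the end nodes $i_0,\tau i_0$ of one subdiagram of type AIV$_m$, with $m$ odd.

Let $\theta_1=\Int(\dot w^\bullet t_1)$, with $t_1\in Z(L)$, be an involution with this diagram. From $\theta_1^2=1$ we see that $\alpha_i(t_1)/\alpha_{\tau i}(t_1)$ is $-1$ for $i\in\{i_0,\tau i_0\}$ and is $1$ otherwise.

We use the standard structure of such pairs: Harish-Chandra's strongly orthogonal roots, the Cayley transform, and Moore's description of the restricted roots (see \cite[Ch.~V, \S4]{Hel}). Write $\ii=\sqrt{-1}$ and $r=|R|$. There is $H\in\mathfrak g$ such that $\operatorname{ad}H$ has eigenvalues $0,\pm1$, $\exp(\pi\ii H)=\dot w^\bullet t_1$, and $G^{\theta_1}=Z_G(H)$. Moreover
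\[
H=H_0+\tfrac12(E+F),\qquad H_0\in\mathfrak t^{\theta_1},\qquad E=\textstyle\sum_k E_k,\quad F=\sum_k F_k.
\]
Here $(E_k,\gamma_k^\vee,F_k)$ are $\mathfrak{sl}_2$-triples for strongly orthogonal positive roots $\gamma_1,\dots,\gamma_r$ whose coroots span $\mathfrak t^{-\theta_1}$. On $\mathfrak t^{-\theta_1}$, the roots $\alpha_{i_0},\alpha_{\tau i_0}$ restrict to $\gamma_r/2$, and each other white simple root restricts to some $(\gamma_k-\gamma_{k+1})/2$.

{\it (a) We have $\alpha_{i_0}(H_0)=-\alpha_{\tau i_0}(H_0)=\pm\frac12$, and $\alpha_i(H_0)=0$ for all other $i$.}

The group $M$ fixes $H$, so it fixes the components $E,H_0,F$ of $H$ in $\mathfrak u_P^+\oplus\mathfrak l\oplus\mathfrak u_P^-$. This settles the black nodes, and then $\theta_1H_0=H_0$ gives $\alpha_{\tau i}(H_0)=-\alpha_i(H_0)$. For every choice of signs, $H$ is conjugate to $H_0+\frac12\sum\pm\gamma_k^\vee$. All roots take values in $\{0,\pm1\}$ on these elements, and (a) follows.

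Fix a real number $\sigma\neq0$. The centralizer of $\exp(\sigma H)$ is $G^{\theta_1}$. Put $C=\cosh(\sigma/2)$ and $S=\sinh(\sigma/2)$. In the $SL_2$ generated by $E$ and $F$, which commutes with $H_0$, we have
\[
\begin{pmatrix}1&0\\C/S&1\end{pmatrix}\begin{pmatrix}C&S\\S&C\end{pmatrix}\begin{pmatrix}1&0\\-C/S&1\end{pmatrix}
=\begin{pmatrix}1&0\\2C/S&1\end{pmatrix}\begin{pmatrix}0&S\\-1/S&0\end{pmatrix}.
\]
The last matrix is conjugate under a diagonal matrix to $\exp(\pi\ii(E+F)/2)$. So conjugating $\exp(\sigma H)$, first by an element of $\exp(\C F)$ and then by an element of $T$, gives an element of
\[
\exp(\C F)\,\dot w^\bullet t_2,\qquad t_2=t_1\exp((\sigma-\pi\ii)H_0)\in Z(L).
\]
By (a), $\alpha_i(t_2)/\alpha_{\tau i}(t_2)$ is $e^{\pm\sigma}$ or $1$, hence positive. Conjugation by $t\in T$ divides both $\alpha_i(t_2)$ and $\alpha_{\tau i}(t_2)$ by $\bar\alpha_\kappa(t)$, where $i\in\kappa$. We can therefore arrive at $g_0=n_0\dot w^\bullet t_0$ with $t_0\in T_{>0}\cap Z(L)$. It satisfies (A1) for a $T$-conjugate $\theta$ of $\theta_1$.

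{\it (b) The element $n_0$ is real.}

The conjugacy class of $g_0$ meets $T(\R)$, so it is stable under complex conjugation. The same then holds for its open $B^-$-orbit, which is the orbit of $g_0$. As $L'$ centralizes $g_0$, we get $\overline{n_0}\,\dot w^\bullet t_0=nt\,g_0\,(nt)^{-1}$ for some $n\in U_P^-$ and $t\in T$. Uniqueness of the factorization in $U_P^-\dot w^\bullet L\,U_P^-$ gives $n=1$ and $t\in T^\theta$. Hence $\overline{n_0}=n_0$.
\end{proof}

\begin{example}
In type AIV$_m$ with $m$ odd, take $v=e_1+e_{m+1}$ and $\xi=e_1^*-qe_{m+1}^*$, where $q>0$ and $q\ne1$. Then $g_0=1-v\xi\in PGL_{m+1}$ is admissible, and $K$ is the stabilizer of the line $\C v$ and the hyperplane $\ker\xi$.
\end{example}

The following result explains why involutions do not suffice.

\begin{proposition}\label{prop:nogo}
Suppose that \eqref{eq:parity} fails, and let $\theta$ be any involution defined over $\R$ with the given diagram. Then $G_{\ge0}G^\theta\not\subset B^-G^\theta$.
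\end{proposition}

\begin{proof}
Consider the Levi subgroup of a subdiagram AIV$_m$ with $m$ odd. On its adjoint quotient $PGL_{m+1}$, the involution is conjugation by $A=1-v\xi/b$, where $v=be_1-e_{m+1}$, $\xi=e_1^*-be_{m+1}^*$ and $b\in\R^\times$. Suppose that an element $g$ of this Levi subgroup lies in $B^-G^\theta$. Then $g\theta(g)^{-1}\in U^-TU^+$, so the $(1,1)$ entry of $gAg^{-1}A$ is nonzero. This means that $(gv)_1(\xi g^{-1})_{m+1}\ne0$.

For $g=x_1(a)\cdots x_m(a)$ we have $(gv)_1=b-a^m$. For $g=x_m(a)\cdots x_1(a)$ we have $(\xi g^{-1})_{m+1}=-a^m-b$. One of these vanishes for some $a>0$.
\end{proof}

From now on we fix an admissible $g_0$, and put $\CS=G/K$ and $o=eK$.

\subsection{The wonderful compactification and the embedding map}\label{sec:wonderful}
Let $T$ act on $\C^R$ by $(t\cdot a)_\kappa=\bar\alpha_\kappa(t)^{-1}a_\kappa$. Let $1_J\in\C^R$ be the indicator vector of $J$, and let $\R^J_{>0}$ be the set of nonnegative vectors with support $J$.

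Suppose that $n\in U_P^-$ commutes with $M$. The roots occurring in $\log n$ are trivial on $T^\theta$, so they lie in $-\sum\mathbb N\bar\alpha_\kappa$. Hence there is a morphism $a\mapsto n(a)$ on $\C^R$ with $n(t\cdot1_R)=tnt^{-1}$. Each $n(a)$ commutes with $L'$ and lies in $U_P^-\cap L_{\supp a}$. We apply this to $n_0$ and $n_1$.

Let $X$ be the wonderful compactification of $\CS$ \cite{DP,DS}. It is smooth and projective, and it inherits the real structure of $\CS$. There is a $T$-equivariant morphism $\bp:\C^R\to X$ with $\bp(1_R)=o$ and the following properties. Put $o_J=\bp(1_J)$.

{\it (a) The map $(n,a)\mapsto n\,\bp(a)$ is an isomorphism from $U_P^-\times\C^R$ onto an open subset $X^0$, and $G\cdot X^0=X$. The group $L'$ fixes every $\bp(a)$.}

{\it (b) The $G$-orbits are the $\CO_J=G\cdot o_J$, and $\bp(a)\in\CO_{\supp a}$. The group $U_J^+$ fixes $F_J=L_J\cdot o_J$ pointwise, and $\CO_J=G\times_{P_J^+}F_J$. In particular, $\CO_\emptyset=G/P$.}

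For the base point $n_1^{-1}o$, whose stabilizer is $G^\theta$, these are the results of \cite{DP}. Multiplying its slice by $n_1(a)$ gives $\bp$ and preserves (a) and (b). Note that $X^0$ is stable under $P^-$ and that $\CO_J\cap X^0=B^-o_J$.

In the wonderful compactification $\overline G$ of $G$, there is a morphism $\epsilon:\C^R\to\overline G$ with $\epsilon(t\cdot1_R)=t\theta(t)^{-1}$. The point $\epsilon_J=\epsilon(1_J)$ commutes with $L_J$ and satisfies $U_J^+\epsilon_J=\epsilon_J=\epsilon_JU_J^-$. By \cite[\S1]{Sp},
\begin{equation}\label{eq:springer}
G\epsilon_JG=\bigsqcup_{v\in W^J,\ y\in W}B^-\dot v\,\epsilon_J\,\dot yB^+ .
\end{equation}

The map $\jmath(gK)=gg_0\delta(g)^{-1}$ is given by
\begin{equation}\label{eq:j}
\jmath(g\,\bp(a))=g\,n_0(a)\,\epsilon(a)\,\dot w^\bullet t_0\,\delta(g)^{-1}.
\end{equation}
So it is regular on $X^0$. By equivariance it extends to a morphism $\jmath:X\to\overline G$, and \eqref{eq:j} holds for all $g$ and $a$.

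\subsection{Total positivity on flag varieties}\label{sec:flag}
Let $\hat G$ be a symmetrizable minimal Kac--Moody group whose torus $\hat T$ has the coroot lattice as its cocharacter lattice. Write $\hat B^\pm=\hat T\hat U^\pm$ and $\hat W$ as usual. In $\CB=\hat G/\hat B^+$ put
\[
C_w=\hat B^+\dot w\hat B^+/\hat B^+,\qquad \CB_{u,w}=C_w\cap\hat B^-\dot u\hat B^+/\hat B^+,\qquad \Omega_v=\dot v\hat U^-\hat B^+/\hat B^+.
\]
A reduced word $\mathbf w=(i_1,\dots,i_m)$ gives \emph{Bott--Samelson coordinates} $(b_k)$ on $C_w\cong\C^m$, through $x_{i_1}(b_1)\dot s_{i_1}\cdots x_{i_m}(b_m)\dot s_{i_m}\hat B^+$.

For $u\le w$, let $\mathbf u_+$ be the rightmost reduced subword of $\mathbf w$ for $u$. The Marsh--Rietsch set $G^{>0}_{\mathbf u_+,\mathbf w}$ consists of the products $g_1\cdots g_m$ with $g_k=\dot s_{i_k}$ at the positions of $\mathbf u_+$ and $g_k\in y_{i_k}(\R_{>0})$ elsewhere. It lies in $\hat U^-\dot u\cap\hat B^+\dot w\hat B^+$. It maps isomorphically onto the positive Richardson cell $\CB^{>0}_{u,w}\cong\R_{>0}^{\ell(w)-\ell(u)}$ \cite{MR,BH21}.

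A point of $\Omega_v$ can be written as $h_-h_+\dot v\hat B^+=h'_+h'_-\dot v\hat B^+$ with $h_\pm,h'_\pm\in\hat U^\pm\cap\dot v\hat U^-\dot v^{-1}$. Sending it to $(h_+\dot v\hat B^+,h'_-\dot v\hat B^+)$ defines an isomorphism $\CB_{u,w}\cap\Omega_v\cong\CB_{u,v}\times\CB_{v,w}$. We use the following results of Bao and He \cite[Theorems A, B and D]{BH24}.

{\it (a) The cell $\CB^{>0}_{u,w}$ is a connected component of $\CB_{u,w}(\R)$. Its closure is $\bigsqcup_{u\le u'\le w'\le w}\CB^{>0}_{u',w'}$.}

{\it (b) For $u\le v\le w$ we have $\CB^{>0}_{u,w}\subset\Omega_v$, and the isomorphism above restricts to $\CB^{>0}_{u,w}\cong\CB^{>0}_{u,v}\times\CB^{>0}_{v,w}$.}

{\it (c) The closure of $\CB^{>0}_{u,w}$ is a closed ball with interior $\CB^{>0}_{u,w}$.}

For a dominant weight $\Lambda$ with highest weight vector $\eta_\Lambda$, let $\Delta_{v\Lambda}(g)$ be the coefficient of $\dot v\eta_\Lambda$ in $g\eta_\Lambda$. Let $\hat T_{\rm ad}$ be the torus whose character lattice is the root lattice. It acts on $\CB$. We record three consequences.

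{\it (d) If $u\le v,v'\le w$, then $\Delta_{v\Lambda}/\Delta_{v'\Lambda}>0$ on $\CB^{>0}_{u,w}$.}

The ratio is finite and nonzero by (b). By (a) it suffices to treat $u=v'=e$ and to check the sign on $\CB^{>0}_{e,v}$. There the ratio is a monomial in the Marsh--Rietsch parameters.

{\it (e) If a cocharacter of $\hat T_{\rm ad}$ contracts one point of $\CB^{>0}_{u,w}$ to $\dot w\hat B^+$, then it contracts all of them to $\dot w\hat B^+$.}

Take $\Lambda$ regular. The vertices of the weight polytope of a point of $\CB_{u,w}$ come from torus fixed points, so they are among the $v\Lambda$ with $u\le v\le w$. By (b), all these weights occur at every positive point. So the polytope is constant on $\CB^{>0}_{u,w}$.

{\it (f) The cell $\CB^{>0}_{e,w}$ is stable under $x_i(\R_{>0})$, and all Bott--Samelson coordinates are positive on it.}

Stability follows from Lusztig's exchange relations \cite[\S1.3]{Lu94}. By \eqref{eq:sl2}, $y_i(b^{-1})=x_i(b)\dot s_i\,x_i(b^{-1})\alpha_i^\vee(b^{-1})$. Hence $\CB^{>0}_{e,w}\subset x_{i_1}(\R_{>0})\dot s_{i_1}\CB^{>0}_{e,s_{i_1}w}$, and we conclude by induction.

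\begin{lemma}\label{lem:wall}
Let $u'<u\le w$ with $\ell(u)=\ell(u')+1$, and let $\xi\in\CB^{>0}_{u,w}$. Let $\xi'\in\CB_{u',w}(\R)$ be sufficiently close to $\xi$. If $\Delta_{u'\Lambda}/\Delta_{u\Lambda}$ is positive at $\xi'$ for every fundamental weight $\Lambda$, then $\xi'\in\CB^{>0}_{u',w}$.
\end{lemma}

\begin{proof}
Let $(\xi_1,\xi_2)\in\CB_{u',u}\times\CB_{u,w}$ be the image of $\xi'$. The point $\xi_2$ is close to $\xi$, so it is positive by (a). The ratios have the same values at $\xi_1$ and at $\xi'$, because $\hat U^-\cap\dot u\hat U^-\dot u^{-1}$ preserves $\Delta_{u\Lambda}$, and preserves $\Delta_{u'\Lambda}$ on $\hat B^-\dot u'\hat B^+$.

Write $u'=us_\beta$ with $\beta>0$. Then $\CB_{u',u}\cong\C^\times$ is a punctured root subgroup, on which the ratio is $\pm b^{\langle\beta^\vee,\Lambda\rangle}$. A real coroot is primitive, so the exponent is odd for some fundamental $\Lambda$. By (d), $\xi_1$ lies on the positive half-line. Now apply (b).
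\end{proof}

Let $\hat G_u^+=\hat U^-(\R)\dot u\hat T_{>0}\hat U^+(\R)$. This is the set of real points of $\hat B^-\dot u\hat B^+$ at which all the $\Delta_{u\Lambda}$ are positive.

\begin{lemma}\label{lem:step}
Let $b>0$. If $s_iu<u$, then $x_i(b)\hat G_u^+\subset\hat G^+_{s_iu}$. If $us_i<u$, then $\hat G_u^+y_i(-b)\subset\hat G^+_{us_i}$. The same inclusions hold for the double cosets $\hat B^-\dot u\hat B^+$.
\end{lemma}

\begin{proof}
An element of $\hat U^-$ is the product of an element of the unipotent radical of the $i$-th negative minimal parabolic subgroup and some $y_i(b')$. By \eqref{eq:sl2},
\begin{equation}\label{eq:step}
x_i(b)y_i(b')\dot s_i=y_i(b^{-1})\alpha_i^\vee(b)x_i(-b^{-1}-b').
\end{equation}
If $u'=s_iu<u$, then $\dot u'^{-1}x_i(\cdot)\dot u'\subset\hat U^+$. This proves the first inclusion. The second follows in the same way from $\dot s_ix_i(b')y_i(-b)=y_i(b^{-1}-b')\alpha_i^\vee(b)x_i(-b^{-1})$.
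\end{proof}

\subsection{Total positivity on partial flag varieties}\label{sec:partial}
Let $(G/P)_{\ge0}$ be the closure of the open cell $(G/P)_{>0}=U^-_{>0}P/P$. It is stable under $G_{\ge0}$. By \cite{MR,Ri},
\begin{equation}\label{eq:rietsch}
(G/P)_{\ge0}=\bigsqcup_{w\in W^\bullet,\ v\le w}\Pi^{>0}_{v,w},
\end{equation}
where $g\mapsto gP$ is an isomorphism from $G^{>0}_{\mathbf v_+,\mathbf w}$ onto $\Pi^{>0}_{v,w}$, and $\Pi^{>0}_{e,w^\bullet}=(G/P)_{>0}$. Apply \S\ref{sec:flag}(b) and (d) to $\tilde G$. We find that $(G/P)_{>0}\subset\dot zU_P^-P/P$ for every $z\in W^\bullet$, and that $\Delta_{z\lambda}/\Delta_\lambda>0$ on $(G/P)_{>0}$ for every dominant character $\lambda$ of $P$.

\section{Total Positivity in the Wonderful Compactification}

\subsection{Two posets attached to the compactification}
Enlarge the Dynkin diagram of $G$ to $I\sqcup R$ by joining each $\kappa\in R$ to its one or two elements with a single edge. The resulting Cartan matrix is symmetrizable. From now on $\hat G$ is the corresponding group, and it contains $\tilde G$. Let $\hat U_I^\pm$ be the unipotent radicals of the standard parabolic subgroups of type $I$. They are normalized by $\tilde G\hat T$.

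Put $c_J=\prod_{\kappa\notin J}s_\kappa$ and $c=c_\emptyset$. The element $c_J$ fixes the roots of $L_J$ and sends every other positive root of $\Phi$ to a positive root outside $\Phi$. Hence $\dot c_J$ commutes with $L_J'$, and
\begin{equation}\label{eq:cJ}
U_J^+\dot c_J\subset\dot c_J\hat U_I^+,\qquad \dot c_JU_J^-\subset\hat U_I^-\dot c_J.
\end{equation}
It also follows that each element of $Wc_JW$ is uniquely $vc_Jy$ with $v\in W^J$ and $y\in W$, and that lengths add in this product.

For $z\in W^\bullet$ put $\hat z=zcz^*$. Its length is $\ell(w^\bullet)+|R|=\dim X$. Define
\begin{gather*}
\sQ=\{u\in\hat W\mid u\le\hat z\text{ for some }z\in W^\bullet\}\subset\textstyle\bigsqcup_JWc_JW,\\
\sP=\{(J,v,w)\mid J\subset R,\ v\in W^JW_\bullet,\ w\in W^\bullet,\ v\le w\},\qquad \phi(J,v,w)=vc_Jw^*.
\end{gather*}
Write $v=\bar vm$ with $\bar v\in W^J$ and $m\in W_\bullet$. Then $\phi(J,v,w)=\bar vc_J(mw^*)$, so $\phi$ is injective. We give $\sQ$ the Bruhat order, and $\sP$ the order pulled back by $\phi$.

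\subsection{The totally nonnegative compactification}
\begin{definition}
Put $X_{\ge0}=\overline{G_{>0}\cdot o}$. For $u=vc_Jy$ with $v\in W^J$ and $y\in W$, put
\[
\mathring X_u=\jmath^{-1}(B^-\dot v\epsilon_J\dot yB^+),\qquad X_u^{>0}=X_{\ge0}\cap\mathring X_u .
\]
\end{definition}

By \eqref{eq:springer} and \eqref{eq:j}, the $\mathring X_u$ partition $X$, and $\mathring X_u$ lies in the part of $\CO_J$ over $B^-\dot vP_J^+/P_J^+$. If $g_0=\dot w^\bullet$, then $\delta(\jmath(x))^{-1}=\jmath(x)$ on $\CS$. In this case $\mathring X_u$, for $u\in W$, is the double Bruhat cell that has label $\delta(u)^{-1}$ in \cite{Bao}.

\begin{theorem}\label{thm:main}
Let the Satake diagram be arbitrary, and let $g_0$ be admissible.
\begin{enumerate}
\item We have $X_{\ge0}=\bigsqcup_{u\in\sQ}X_u^{>0}$, and $\phi$ is a bijection from $\sP$ onto $\sQ$. For $(J,v,w)\in\sP$ we have a semi-algebraic isomorphism
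\[
G^{>0}_{\mathbf v_+,\mathbf w}\times\R^J_{>0}\xrightarrow{\sim}X^{>0}_{\phi(J,v,w)},\qquad(g,a)\mapsto g\,\bp(a).
\]
\item For $u\in\sQ$ we have $\overline{X_u^{>0}}=\bigsqcup_{u'\in\sQ,\ u\le u'}X_{u'}^{>0}$.
\item For $u\in\sQ$, the cell $X_u^{>0}$ is a connected component of $\mathring X_u(\R)$.
\item For each $z\in W^\bullet$ there is an isomorphism $\varphi_z:\dot zX^0\to C_{\hat z}$, defined over $\R$, which sends $\mathring X_u\cap\dot zX^0$ onto $\CB_{u,\hat z}$. If $u\le\hat z$, then $X_u^{>0}\subset\dot zX^0$ and $\varphi_z(X_u^{>0})=\CB^{>0}_{u,\hat z}$.
\item For $u\in\sQ$, the closure $\overline{X_u^{>0}}$ is a closed ball of dimension $\dim X-\ell(u)$ with interior $X_u^{>0}$. Thus $X_{\ge0}=\overline{X_e^{>0}}$ is a regular CW complex homeomorphic to a closed ball.
\end{enumerate}
\end{theorem}

\begin{example}
For $PGL_2/PO_2$, the variety $X$ is the plane of symmetric matrices $\left(\begin{smallmatrix}p&q\\q&s\end{smallmatrix}\right)$ up to scalars. The set $X_{\ge0}$ is the half-disc $p,q,s\ge0$, $ps\ge q^2$. Here $\hat W=S_3$, and the five cells correspond to the five elements of length at most $2$. The two charts $p\ne0$ and $s\neq0$ cover $X_{\ge0}$, but they miss the $T$-fixed point $p=s=0$.
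\end{example}

\subsection{The charts}
For $g\in\tilde G$ and $a\in\C^R$, define
\[
\hat\epsilon(a)=\prod_{\kappa\in R}x_\kappa(a_\kappa)\dot s_\kappa,\qquad
\Psi(g,a)=g\,n_0(a)\,\hat\epsilon(a)\,\dot w^\bullet t_0\,\delta(g)^{-1}\in\hat G .
\]
Then $\Psi(hg,a)=h\Psi(g,a)\delta(h)^{-1}$, and $\Psi(gl,a)=\Psi(g,a)$ for $l\in L'$.

\begin{lemma}\label{lem:Psi}
\begin{enumerate}
\item We have $g\,\bp(a)\in\mathring X_u$ if and only if $\Psi(g,a)\in\hat B^-\dot u\hat B^+$.
\item For $w\in W^\bullet$ and $v\le w$, we have $\Pi^{>0}_{v,w}=(G/P)_{\ge0}\cap\mathring X_{vcw^*}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J=\supp a$. By \eqref{eq:sl2}, $\hat\epsilon(a)\in\hat U_I^-\,\hat t\,\dot c_J\,\hat U_I^+$, where $\hat t=\prod_{\kappa\in J}\alpha_\kappa^\vee(a_\kappa)$. Also $\epsilon(a)=t\epsilon_J$, where $t\in T$ acts on $\tilde G$ in the same way as $\hat t$. So for Part (1) it suffices to compare the double cosets of $g_1\epsilon_Jg_2$ and $g_1\dot c_Jg_2$, for $g_1,g_2\in\tilde G$.

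Write $g_1\in B^-\dot v\,l\,U_J^+$ with $v\in W^J$ and $l\in L_J'$. Write $lg_2\in U_J^-(U^-\cap L_J)\dot yB^+$ with $y\in W$. We have $\dot v(U^-\cap L_J)\dot v^{-1}\subset U^-$. The properties of $\epsilon_J$ now give $g_1\epsilon_Jg_2\in B^-\dot v\epsilon_J\dot yB^+$, and \eqref{eq:cJ} gives $g_1\dot c_Jg_2\in\hat B^-\dot v\dot c_J\dot y\hat B^+$.

For Part (2), let $g\in U^-\dot v\cap B^+\dot wB^+$. Then
\[
\Psi(g,0)\in U^-\dot v\dot c\,\dot w^\bullet U^+\delta(\dot w)^{-1}\hat B^+=U^-\dot v\dot c\,U_P^-(U^+\cap L)\dot w^*\hat B^+\subset\hat B^-\dot v\dot c\dot w^*\hat B^+ .
\]
The last step uses \eqref{eq:cJ} and the minimality of $w^*$ in $W_\bullet w^*$. Since $\phi$ is injective, the claim follows from \eqref{eq:rietsch}.
\end{proof}

Let $z\in W^\bullet$ and $x=\dot zn\,\bp(a)\in\dot zX^0$, with $n\in U_P^-$. Write
\[
\dot z\,n\,n_0(a)=n_-n_+\dot z,\qquad n_\pm\in U^\pm\cap\dot zU_P^-\dot z^{-1}.
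\]
Put $\vartheta=\Int(\dot w^\bullet t_0)\circ\delta$, so that $\vartheta(n)\in U_P^+$. Define
\begin{equation}\label{eq:chart}
\varphi_z(x)=n_-^{-1}\Psi(\dot zn,a)\hat B^+=n_+\dot z\;\hat\epsilon(a)\;\vartheta(n)^{-1}\dot z^*\hat B^+\in C_{\hat z}.
\end{equation}

\begin{proposition}\label{prop:chart}
The map $\varphi_z:\dot zX^0\to C_{\hat z}$ is an isomorphism over $\R$. It is equivariant for a homomorphism $T\to\hat T_{\rm ad}$, and it sends $\mathring X_u\cap\dot zX^0$ onto $\CB_{u,\hat z}$.
\end{proposition}

\begin{proof}
For $t\in T$, define $\hat t\in\hat T_{\rm ad}$ by $\alpha_i(\hat t)=\alpha_i(t)$ and $\alpha_\kappa(\hat t)=\bar\alpha_\kappa(t)^{-1}$. Then $c(\hat t)$ acts on $\tilde G$ as $\theta(t)$. So \eqref{eq:chart} gives $\varphi_z(z(t)x)=z(\hat t)\varphi_z(x)$.

Use a reduced word for $\hat z$ that concatenates words for $z$, $c$ and $z^*$. The Bott--Samelson coordinates of $\varphi_z(x)$ are then those of $n_+\dot zB^+$, followed by the $a_\kappa$, followed by those of $\vartheta(n)^{-1}\dot z^*B^+$.

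For a root $\beta$ of $U_P^+$, let $n_\beta$ be the coordinate of $\log n$ along $-\beta$. If $z\beta<0$, then $-z\beta$ is an inversion of $z^{-1}$. If $z\beta>0$, then $-\theta\beta$ is an inversion of $(z^*)^{-1}$, because $(z^*)^{-1}\theta\beta=\delta(z\beta)$. So the first and third groups of coordinates together consist of one function $b_\beta$ for each $\beta$. This function has the same $T$-weight as $n_\beta$. At the origin, $db_\beta$ is a nonzero multiple of $dn_\beta$ modulo the $da_\kappa$.

Thus $\varphi_z$ is a graded map of positively graded affine spaces with invertible linear part, and so it is an isomorphism. The last assertion follows from Lemma~\ref{lem:Psi}(1).
\end{proof}

For $u\le\hat z$ put
\[
Y_{u,z}=\varphi_z^{-1}(\CB^{>0}_{u,\hat z}).
\]
This is a connected component of $(\mathring X_u\cap\dot zX^0)(\R)$.

\begin{lemma}\label{lem:split}
Let $v\in W^J$ and $y\in W$. Then $vc_Jy\le\hat v$ if and only if $y\le v^*$. In that case
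\[
Y_{vc_Jy,\,v}=\{\dot vn\,\bp(a)\mid n\in U_P^-,\ \dot vnP\in Y_{vcy,\,v},\ a\in\R^J_{>0}\}.
\]
\end{lemma}

\begin{proof}
A reduced subword for $vc_Jy$ in our word for $\hat v$ has the form $v_1c_Jy_1$ with $v_1\le v$ and $v_1\in vW_J$. So $v_1=v$ and $y_1=y$. This proves the first claim.

By \eqref{eq:sl2}, and because $x_\kappa(\cdot)$ acts trivially on $\tilde G\hat B^+/\hat B^+$, the Marsh--Rietsch parametrization now reads
\[
\CB^{>0}_{vc_Jy,\,\hat v}=\{\dot v\,\hat\epsilon(a)\,\xi\mid a\in\R^J_{>0},\ \xi\in\CB^{>0}_{y,v^*}\}.
\]
So $\dot vn\,\bp(a)$ lies in $Y_{vc_Jy,v}$ if and only if $a\in\R^J_{>0}$, $n_+=1$ and $\vartheta(n)^{-1}\dot v^*\hat B^+\in\CB^{>0}_{y,v^*}$. For such $a$ we have $\dot vn_0(a)\dot v^{-1}\in U^-$. Hence $n_+=1$ means $\dot vn\dot v^{-1}\in U^-$. The conditions on $n$ are therefore the same as for $J=\emptyset$.
\end{proof}

\subsection{Positivity of the charts}
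We start in the closed orbit.

\begin{proposition}\label{prop:closed}
For every $z\in W^\bullet$ we have $Y_{c,z}=(G/P)_{>0}$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:Psi}(2) and \S\ref{sec:partial}, $(G/P)_{>0}$ is connected, is open and closed in $\mathring X_c(\R)$, and lies in $\dot zX^0$. So it suffices to show that $Y_{c,z}$ meets $(G/P)_{\ge0}$.

Pass from $\hat z=zcz^*$ to $c$ by removing one letter at a time, first the letters of $z^*$ from the right and then those of $z$ from the left. We prove the following for each $u$ in this chain.

{\it (a) There is $n\in U_P^-(\R)$ with $\dot znP\in(G/P)_{\ge0}\cap Y_{u,z}$ and $\Psi(\dot zn,0)\in\hat G_u^+$.}

For $u=\hat z$ take $n=1$, since $\Psi(\dot z,0)\in\dot z\dot c\dot z^*T_{>0}$. Assume (a) for $u$, and let $u'$ be the next element. Put $h(b)=y_{\delta i}(b)$ if $u'=us_i$ is a step on the right, and $h(b)=x_i(b)$ if $u'=s_iu$ is a step on the left. For $b>0$ we have $h(b)\dot znP\in(G/P)_{\ge0}$, and Lemma~\ref{lem:step} gives $\Psi(h(b)\dot zn,0)\in\hat G^+_{u'}$.

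For small $b\ge0$ write $h(b)\dot zn=\dot zn_bq_b$ in $\tilde G$. Here $n_b\in U_P^-(\R)$, and $q_b$ is a continuous path of real points in the preimage of $P$, starting at $1$. Fix a small $b>0$. By Lemma~\ref{lem:Psi}(1), the path $\Psi(\dot zn_bq_{b'},0)$, $0\le b'\le b$, stays in $\hat B^-\dot u'\hat B^+$. The $\Delta_{u'\Lambda}$ do not change sign along it, so $\Psi(\dot zn_b,0)\in\hat G^+_{u'}$.

By \eqref{eq:chart}, the path $\varphi_z(\dot zn_bP)$ therefore has a continuous lift to $\hat G$ that lies in $\hat G_u^+$ for $b=0$ and in $\hat G_{u'}^+$ for $b>0$. On this lift, $\Delta_{u\Lambda}$ and $\Delta_{u'\Lambda}$ are both positive for small $b>0$. Lemma~\ref{lem:wall} gives $\dot zn_bP\in Y_{u',z}$. This proves (a) for $u'$.
\end{proof}

The next lemma lets us pass from one chart to another. Note that $\dot zX^0$ depends only on the coset $zW_\bullet$.

\begin{lemma}\label{lem:edge}
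Let $x=\dot zn\,\bp(a)$ be a real point with all $a_\kappa\ge0$. Let $\beta\in W_\bullet\alpha_i$ with $i\in I_\circ$. If $b_\beta(x)\ne0$, then $x\in\dot z\dot s_\beta X^0$.
\end{lemma}

\begin{proof}
Consider the sum of the coefficients of the white simple roots. It is $1$ for $\beta$, at least $1$ for every root of $U_P^+$, and $2$ for every $\bar\alpha_\kappa$. Comparing weights, we see that $b_\beta$ is a multiple of $n_\beta$. So $n_\beta\ne0$.

Since $L'$ fixes $\bp(a)$, we may conjugate $n$ by $W_\bullet$ and assume that $\beta=\alpha_i$. We must then show that $n\,\bp(a)\in\dot s_iX^0$. Choose a cocharacter $\chi$ that vanishes on $\alpha_i$ and is positive on the other simple roots. Then
\[
\lim_{t\to\infty}\chi(t)\,n\,\bp(a)=y_i(b)\,\bp(a'),\qquad b\neq0,
\]
where $a'_\kappa=a_\kappa$ if $\bar\alpha_\kappa=2\alpha_i$, and $a'_\kappa=0$ otherwise. As $\dot s_iX^0$ is open and $T$-stable, it suffices to show that it contains this limit.

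If $a'=0$, this is clear from \eqref{eq:sl2}. Otherwise $\theta\alpha_i=-\alpha_i$, and $\bp(a')\in T_{>0}\,o_{\{\kappa\}}$ for $\kappa=\{i\}$. By (A2), the subgroup $SO_2$ of the $i$-th $SL_2$ fixes $o$. It commutes with $\chi$, so it fixes $o_{\{\kappa\}}=\lim\chi(t)o$. The Iwasawa decomposition of $SL_2(\R)$ now gives $\dot s_i^{-1}y_i(b)\bp(a')\in B^-o_{\{\kappa\}}\subset X^0$.
\end{proof}

Put $X_{>0}=U^-_{>0}T_{>0}\cdot o$.

\begin{proposition}\label{prop:top}
For every $z\in W^\bullet$ we have $Y_{e,z}=X_{>0}$. Moreover $X_{\ge0}=\overline{X_{>0}}$, and
\begin{equation}\label{eq:local}
X_{\ge0}\cap\dot zX^0=\bigsqcup_{u\le\hat z}Y_{u,z}.
\end{equation}
\end{proposition}

\begin{proof}
Since $L'$ fixes the slice, Lemma~\ref{lem:split} and Proposition~\ref{prop:closed} give $Y_{e,e}=X_{>0}$.

{\it (a) The sets $Y_{e,z}$ have a common point.}

Fix $q\in(G/P)_{>0}=Y_{c,z}$. Write $a_\kappa^z$ for the coordinates $a_\kappa$ on $\dot zX^0$. The union of the strata with $u\le c$ is open in the chart. Take a small box around $q$ inside this union, in the coordinates $(n,a)$. The part of the box where all $a^z_\kappa>0$ is connected. Its labels lie in $W$ and are at most $c$, so it lies in $\mathring X_e$. It meets $Y_{e,z}$, because $q\in\overline{Y_{e,z}}$ and all $a_\kappa^z$ are positive on $Y_{e,z}$ by \S\ref{sec:flag}(f). So it is contained in $Y_{e,z}$.

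It remains to see that $a_\kappa^z$ and $a_\kappa^e$ have the same sign near $q$. They are local equations of the same boundary divisor, so their ratio is a unit. Write $q=\dot znP$ and $\dot zn=n'h$, with $n,n'\in U_P^-$ and $h\in P$. The group $P$ acts on the normal line to this divisor at $o_\emptyset$ by the character $-\bar\alpha_\kappa$. Hence $(a^z_\kappa/a^e_\kappa)(q)=\bar\alpha_\kappa(h)$. Now $\bar\alpha_\kappa$ is a difference of dominant characters $\lambda$ of $P$, and $\lambda(h)=(\Delta_\lambda/\Delta_{z\lambda})(q)>0$ by \S\ref{sec:partial}. This proves (a).

{\it (b) The sets $Y_{e,z}$ coincide.}

Call $z$ and $z_1$ adjacent if $z_1W_\bullet=zs_\beta W_\bullet$ for some $\beta\in W_\bullet\alpha_i$ with $i\in I_\circ$. This relation is symmetric and makes $W^\bullet$ a connected graph. If $z$ and $z_1$ are adjacent, then \S\ref{sec:flag}(f) and Lemma~\ref{lem:edge} give $Y_{e,z}\subset\dot z_1X^0$. The connected set $Y_{e,z}$ meets the component $Y_{e,z_1}$ by (a), so it is contained in it. By symmetry, (b) follows.

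{\it (c) The set $X_{>0}$ is stable under $G_{\ge0}$.}

Stability under $U^-_{\ge0}$ and $T_{>0}$ is clear. For $z=w^\bullet$ we have $n_-=1$ in \eqref{eq:chart} and $\dot z^{-1}U^+\dot z=U_P^-(U^+\cap L)$. By the equivariance properties of $\Psi$, the chart $\dot zX^0$ is $U^+$-stable and $\varphi_z$ is $U^+$-equivariant. So $Y_{e,w^\bullet}$ is stable under $U^+_{\ge0}$ by \S\ref{sec:flag}(f). Now (c) follows from (b).

By (c), $G_{>0}\cdot o=U^+_{>0}X_{>0}\subset X_{>0}$. Conversely, $X_{>0}\subset G_{\ge0}\cdot o\subset X_{\ge0}$. So $X_{\ge0}=\overline{X_{>0}}$. Taking closures in each chart and using \S\ref{sec:flag}(a), we obtain \eqref{eq:local}.
\end{proof}

\subsection{The covering property}
\begin{proposition}\label{prop:cover}
Let $u=vc_Jy$ with $v\in W^J$ and $y\in W$. Then $X_u^{>0}\subset B^-\dot v\,o_J\subset\dot vX^0$.
\end{proposition}

\begin{proof}
The second inclusion holds because $\dot v^{-1}U^-\dot v\subset U^-U_J^+$. Put $\mathcal U=\bigcup_z\dot zX^0$. We first treat the points of $\mathcal U$, and then show that there are no others.

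{\it (a) For every $z\in W^\bullet$ we have $Y_{c_J,z}\subset X^0$.}

We use induction on $\ell(z)$. If $z\ne e$, choose $i$ with $zs_i<z$. Then $i\in I_\circ$. Let $z_1$ be the minimal element of $zs_iW_\bullet$. The Marsh--Rietsch set of $(c_J,\hat z)$ begins with the factor $U^-_{z,>0}$. So the first $\ell(z)$ Bott--Samelson coordinates are positive on $Y_{c_J,z}$, by \S\ref{sec:flag}(f). One of them is $b_{\alpha_i}$. All $a_\kappa$ are nonnegative there by continuity. Lemma~\ref{lem:edge} and \eqref{eq:local} now give $Y_{c_J,z}\subset Y_{c_J,z_1}$, which proves (a).

{\it (b) If $x\in X_u^{>0}\cap\mathcal U$, then $x\in B^-\dot v\,o_J$.}

We have $x\in B^-\dot vx'$ for some $x'\in F_J$. Suppose that $v'=s_iv<v$ and $b>0$. Then $v'\in W^J$, and $v'^{-1}\alpha_i$ is a root of $U_J^+$, so its root subgroup fixes $x'$. By \eqref{eq:step}, $x_i(b)x\in B^-\dot v'x'$. By Lemmas~\ref{lem:step} and \ref{lem:Psi}, this point has label $v'c_Jy$.

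Repeating this, we find $h_+\in U^+_{\ge0}$ such that $h_+x$ lies in $B^-x'$ and has label $c_Jy$. The same two lemmas give $h_-\in U^-_{\ge0}$ such that $h_-h_+x$ has label $c_J$. We may take $h_\pm$ so close to $1$ that $h_-h_+x\in\mathcal U$. This point lies in $X_{\ge0}$, so it lies in $X^0$ by \eqref{eq:local} and (a). Hence $x'\in X^0\cap F_J=(B^-\cap L_J)o_J$. Since $v\in W^J$, we get (b).

{\it (c) We have $X_{\ge0}\subset\mathcal U$.}

The set $X^T$ is finite, since $X$ has finitely many $G$-orbits. Choose a regular dominant cocharacter $\chi$ with $X^\chi=X^T$, and consider the flow $\chi(e^t)$ on the compact set $X_{\ge0}$. Embed $X$ equivariantly in a projective space. The $\chi$-weight, averaged with respect to the squared absolute values of the weight coordinates, is a continuous function $f$ that increases strictly along nonconstant orbits.

A point of $B^-\dot v\,o_J$ with $v\in W^J$ has forward limit $\dot v\,o_\emptyset$, because $v\bar\alpha_\kappa$ is a sum of positive roots for $\kappa\in J$. So by (b), the forward limit of a point of $X_{\ge0}\cap\mathcal U$ lies in $\mathcal U$. Every point of $X_{>0}\subset\dot w^\bullet X^0$ has backward limit $\dot w^\bullet o_\emptyset$.

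Suppose that the compact invariant set $X_{\ge0}\setminus\mathcal U$ is nonempty, and let $p$ minimize $f$ on it. Then $p$ is a fixed point. Let $N$ be a compact neighbourhood of $p$ that contains no other fixed point. Choose $p_k\in X_{>0}$ converging to $p$. The backward orbit of $p_k$ leaves $N$. Let $p'_k$ be the first point at which it meets $\partial N$. The time needed to reach $p'_k$ tends to infinity, since $p$ is fixed.

Let $p'\in X_{\ge0}\cap\partial N$ be a limit point of the $p'_k$. Its forward orbit stays in $N$, so it converges to $p$. Then $f(p')<f(p)$, so $p'\in\mathcal U$ by the choice of $p$. Its forward limit $p$ therefore lies in $\mathcal U$, a contradiction.
\end{proof}

\subsection{Proof of the main theorem}
We need a standard consequence of the topological Poincar\'e conjecture. Its use in total positivity goes back to \cite{GKL}.

\begin{lemma}\label{lem:ball}
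A compact topological manifold with boundary whose interior is homeomorphic to $\R^d$ is a closed ball.
\end{lemma}

\begin{proof}
Call the manifold $Z$, and assume $d\ge1$. By Brown's theorem, $\partial Z$ has a collar. Choose subsets $N_1\supset S_1\supset N_2\supset S_2$ of the interior, where the $N_k$ are subcollars with the boundary removed and the $S_k$ are complements of round balls in $\R^d$. The inclusions $N_2\subset N_1$ and $S_2\subset S_1$ are homotopy equivalences, hence so is $N_2\subset S_1$. Thus the closed manifold $\partial Z$ is a homotopy $(d-1)$-sphere, and so it is a sphere. Removing half of the collar identifies $Z$ with a compact region of $\R^d$ bounded by a bicollared sphere. This region is a ball by the generalized Schoenflies theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:cover} and \eqref{eq:local}, the set $X_u^{>0}$ is nonempty exactly when $u\in\sQ$. For $u=\bar vc_Jy\in\sQ$ with $\bar v\in W^J$, they also give
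\begin{equation}\label{eq:cell}
u\le\hat{\bar v},\qquad X_u^{>0}=Y_{u,\bar v}\cong\R_{>0}^{\dim X-\ell(u)}.
\end{equation}

\begin{itemize}[leftmargin=*]
\item We prove Part (2). The charts are open and cover $X_{\ge0}$. In each of them the assertion follows from \eqref{eq:local} and \S\ref{sec:flag}(a).

\item We prove Part (3). The cell is connected and open in $\mathring X_u(\R)$ by \eqref{eq:cell}. It is closed there because $X_{\ge0}$ is closed.

\item We prove Part (1). By Part (2) and Proposition~\ref{prop:closed}, $X_{\ge0}\cap G/P=\overline{X_c^{>0}}=(G/P)_{\ge0}$. So by Lemma~\ref{lem:Psi}(2), the elements of $\sQ\cap WcW$ are the $vcw^*$ with $w\in W^\bullet$ and $v\le w$, and $X^{>0}_{vcw^*}=\Pi^{>0}_{v,w}$. For $\bar v\in W^J$, Lemma~\ref{lem:split} and \eqref{eq:cell} show that $\bar vc_Jy\in\sQ$ if and only if $\bar vcy\in\sQ$. Hence $\phi(\sP)=\sQ$.

Let $(J,v,w)\in\sP$, and write $v=\bar vm$ with $\bar v\in W^J$ and $m\in W_\bullet$. Lemma~\ref{lem:split} identifies $X^{>0}_{\phi(J,v,w)}$ with $\Pi^{>0}_{v,w}\times\R^J_{>0}$, through $(\dot{\bar v}nP,a)\mapsto\dot{\bar v}n\,\bp(a)$. An element $g\in G^{>0}_{\mathbf v_+,\mathbf w}\subset U^-\dot v$ can be written as $\dot{\bar v}nh$ with $n\in U_P^-$ and $h\in L'U_J^+$. The element $h$ lies in $P$ and fixes $\bp(a)$ for $a\in\R^J_{>0}$. So $gP=\dot{\bar v}nP$ and $g\,\bp(a)=\dot{\bar v}n\,\bp(a)$. This gives the parametrization.

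\item We prove Part (4). By Proposition~\ref{prop:chart} and \eqref{eq:local}, it remains to show that $X_u^{>0}\subset\dot zX^0$ when $u\le\hat z$. Choose a cocharacter $\chi$ with $X^\chi=X^T$ that contracts $\dot zX^0$ to $\dot z\,o_\emptyset$.

The limit of a point $x\in X_u^{>0}$ under $\chi$ is a $T$-fixed point of $X_{\ge0}$. By Proposition~\ref{prop:cover} it is the origin $\dot z_1o_\emptyset$ of some chart, and then $x\in\dot z_1X^0$. By the equivariance of $\varphi_{z_1}$ and \S\ref{sec:flag}(e), all points of $Y_{u,z_1}$ have this same limit. Since $Y_{u,z_1}$ is a neighbourhood of $x$ in $X_u^{>0}$, the limit is locally constant on the connected set $X_u^{>0}$. It equals $\dot z\,o_\emptyset$ on the nonempty subset $Y_{u,z}$, and hence everywhere. So $X_u^{>0}\subset\dot zX^0$.

\item We prove Part (5). The map $\varphi_z$ identifies $\overline{X_u^{>0}}\cap\dot zX^0$ with $\overline{\CB^{>0}_{u,\hat z}}\cap C_{\hat z}$. This is an open subset of $\overline{\CB^{>0}_{u,\hat z}}$, since a Schubert cell is open in its closure. By \S\ref{sec:flag}(c) and Proposition~\ref{prop:cover}, the compact space $\overline{X_u^{>0}}$ is therefore a topological manifold with boundary, and its interior is $X_u^{>0}$. Now apply \eqref{eq:cell} and Lemma~\ref{lem:ball}.\qedhere
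\end{itemize}
\end{proof}

We finish by returning to the open orbit. Let $\omega$ be the Chevalley involution, which exchanges $x_i(b)$ and $y_i(b)$, and put $H^{>0}_{\mathbf v_+,\mathbf w}=\omega(G^{>0}_{\mathbf v_+,\mathbf w})$.

\begin{corollary}\label{cor:open}
For every Satake diagram, the space $\CS_{\ge0}=X_{\ge0}\cap\CS$ is contractible and is contained in $B^-o\cap B^+o$. It is the union of the cells $X_u^{>0}$ with $u\le w^\bullet$. For $v\in W_\bullet$ and $w\in W^\bullet$ with $v\le w$, put $u=vw^*$. Then $(g,a)\mapsto g\,\bp(a)$ gives isomorphisms
\[
G^{>0}_{\mathbf v_+,\mathbf w}\times\R^R_{>0}\xrightarrow{\sim}X_u^{>0},\qquad
H^{>0}_{\mathbf v_+,\mathbf w}\times\R^R_{>0}\xrightarrow{\sim}X^{>0}_{\delta(u)^{-1}}.
\]
\end{corollary}

\begin{proof}
The space $\CS_{\ge0}$ is a subset of a closed ball containing its interior, so it is contractible. The list of cells and the first isomorphism are the case $J=R$ of Lemma~\ref{lem:split} and Theorem~\ref{thm:main}(1). Each $u\le w^\bullet$ lies below both $cw^\bullet$ and $w^\bullet c$. So Theorem~\ref{thm:main}(4) gives $\CS_{\ge0}\subset X^0\cap\dot w^\bullet X^0$. These two charts meet $\CS$ in a single $B^-$-orbit and a single $B^+$-orbit respectively, and both contain $o$.

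For the second isomorphism, consider the anti-involution $\psi(g)=\omega\delta(g)^{-1}$. The element $\psi(g_0)$ has the form $n_0'\dot w^\bullet t_0'$, where $n'_0\in U_P^-(\R)$ commutes with $M$ and $t'_0\in T_{>0}\cap Z(L)$. Its automorphism is $\omega\Theta^{-1}\omega$, which satisfies (A2) and has fixed-point group $\omega(K)$.

Since $B^+o$ is open, we have $o=nt\,n_1^{-1}o$ for a unique $n\in U_P^+$ and some $t\in T$. The group $M$ fixes $o$ and $tn_1^{-1}o$, so it commutes with $n$. Applying $\omega$, we see that (A1) holds as well. Thus $\psi(g_0)$ is admissible.

The isomorphism $G/\omega(K)\to G/K$ induced by $\omega$ matches the totally nonnegative parts and the positive torus orbits. It intertwines the two embedding maps through $\psi$, so it sends the label $u$ to $\delta(u)^{-1}$. The second isomorphism now follows from the first, applied to $\psi(g_0)$.
\end{proof}

\end{document}
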